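\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\s}{\mathbf S}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\ov}{\overline}
\newcommand{\tw}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\grad}{grad}
\numberwithin{equation}{section}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The moduli space of trigonal curves is aspherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
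\begin{abstract}
We prove that the moduli orbifold of smooth trigonal curves of genus $g\geq 5$ has contractible universal cover. We prove the same for triple covers of genus $g\ge2$ with a marked fiber of any ramification type. In both cases the universal cover is a dense open subset of a CAT(0) space, obtained by letting the branch points collide. The main step is a curvature bound at the collisions. It comes from a flow on configuration space that shrinks all lengths as the weight of the branch points increases.
\end{abstract}
\maketitle

\section{Introduction}

Teichm\"uller space is contractible, so the homotopy type of the orbifold $\M_g$ is determined by the mapping class group. The hyperelliptic locus is aspherical too, because the branch points of a smooth double cover are distinct and configuration spaces are aspherical. For the next stratum of the gonality stratification this argument breaks down. Two branch points of a triple cover can merge while the curve stays smooth. The trigonal locus is therefore a cover of a configuration space with a divisor filled in, and filling in a divisor can create higher homotopy. We show that here it does not.

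Let $\T_g$ be the moduli stack of degree three maps $C\to P$, where $C$ is a smooth connected complex curve of genus $g$ and $P\cong\P^1$. Every kind of ramification is allowed. For $g\geq5$ the trigonal pencil is unique, and $\T_g$ is the trigonal locus in $\M_g$.

\begin{introtheorem}\label{A}
For every $g\geq4$, the universal cover of $\T_g$ is a contractible complex manifold.
\end{introtheorem}
\begin{proof} This is part of Theorem~\ref{unmarked}. \end{proof}

In particular, for $g\ge5$ every component of the locus of trigonal curves in Teichm\"uller space is aspherical. The group $\pi_1(\T_g)$ has a subgroup of finite index with a finite classifying space, obtained by adding a level structure. The cohomology of $\T_g$, whose stable rational part was computed by Zheng \cite{Zh}, is the cohomology of this group.

Where can a contraction come from? Our starting point is Deopurkar's study of trigonal curves with a marked fiber \cite{D}. He compactifies their moduli space by assigning a weight to the $b=2g+4$ branch points and letting light points collide. In the last of his weighted models, any $b-1$ of the points may coincide, and the branch morphism takes values in a weighted projective space. This space carries a flat cone metric, given by hypergeometric periods. We pull the metric back. The branch morphism has ramification index three along the divisor of triple ramification \cite[\S7]{D}, and for $b\geq 6$ this makes the cone angle there at least $2\pi$. The divisor of singular curves is removed, so in the universal cover it acquires infinite angle. In codimension one, then, the curvature is non-positive.

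Write $\T_{g;1/r}$, for $r=1,2,3$, for the stack of smooth connected triple covers of genus $g$ together with a point of $P$ around which the monodromy has order $r$.

\begin{introtheorem}\label{B}
For $g\geq2$ and $r=1,2,3$, the universal cover of $\T_{g;1/r}$ is a contractible complex manifold. Its completion in the flat metric is a CAT(0) space.
\end{introtheorem}
\begin{proof} This is part of Theorem~\ref{induction}. \end{proof}

What happens when more than two points collide? The curve then acquires a double or triple point, which can be arbitrarily complicated, and all the difficulty is concentrated there. The local models are the components $Y$ of the space of smooth triple covers of the affine line with $k$ branch points. Each weight $0<\mu<1/k$ gives $Y$ a flat cone metric. Let $R_\mu(Y)$ be the completion of the universal cover of $Y$.

\begin{introtheorem}\label{C}
Every such $Y$ is aspherical. If $\mu<1/k$ and $\mu\leq1/6$, then $R_\mu(Y)$ is CAT(0).
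\end{introtheorem}
\begin{proof} This is also part of Theorem~\ref{induction}. \end{proof}

The bound $1/6$ is sharp, since the cone angle along the divisor of triple ramification is $3\pi(1-2\mu)$.

Let us place these results among earlier ones. Fundamental groups of trigonal loci have been studied by Bolognesi and L\"onne \cite{BL} and by L\"onne \cite{Lo}. As far as we know, the asphericity of $\T_g$ was open for every $g\geq5$. Natural moduli spaces of curves with extra structure need not be aspherical: Chen, Huang, Qiu and Yu \cite{CHQY} have shown that the principal strata of abelian differentials are not, in genus at least seven. Our metrics are those of Deligne--Mostow \cite{DM}, Thurston \cite{Th} and Couwenberg--Heckman--Looijenga \cite{CHL}. For twelve points of weight $1/6$ they underlie the ball quotients of Heckman--Looijenga \cite{HL} and Kond\=o \cite{Ko}. For more points the completed configuration space is only a cone manifold.

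The method of proving asphericity through a CAT(0) completion is Allcock's \cite{Al00,Al13}. Its local input is the subject of conjectures of Allcock \cite{Al13} and of Panov and Petrunin \cite{PP16}; see also \cite{PP26} for recent work on braid spaces. When all local monodromies are equal, $Y$ is a configuration space, and the curvature bound of Theorem~\ref{C} is a statement of their kind. We include a proof of that case because the induction needs it. Our concern is with the other components. We do not use the solution of the $K(\pi,1)$ problem for Artin groups \cite{OAI}.

Two features of the proof deserve mention. First, we never classify closed geodesics. We increase the weight instead, and show that after a suitable isotopy all lengths decrease, tending to zero on the link as $k\mu\to1$. Bowditch's theory of short loops \cite{Bow} turns this into a curvature bound. Second, Theorems~\ref{B} and~\ref{C} are proved together. The cones with fewer than $k$ points give the global geometry with $k$ points. That geometry shows that the local fundamental groups inject, and this is what we need in order to treat the cone with $k$ points.

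\subsubsection*{Organization}
Section~\ref{metrics} describes the metrics on spaces of branch points, and Section~\ref{flow} shows how they vary with the weight. Section~\ref{loops} gives the criterion that converts this variation into a curvature bound. We prove Theorems~\ref{B} and~\ref{C} in Section~\ref{marked}. In Section~\ref{sec:unmarked} we remove the marked fiber, which requires complex hyperbolic geometry in place of flat geometry.

\subsubsection*{Conventions}
Everything is over $\C$, and smooth Deligne--Mumford stacks are regarded as orbifolds. Covering spaces carry the induced length metric. CAT(0) spaces are complete and geodesic. We use freely that a Euclidean cone is CAT(0) exactly when its link is CAT(1), together with the local version of this fact \cite[II.3.14]{BH}. We abbreviate $z_i-z_j$ to $z_{ij}$.

\section{Metrics on spaces of branch points}\label{metrics}

\subsection{The potential}
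Fix $k\geq2$. Put $V=V_k=\C^k/\C(1,\dots,1)$, and let $V^\circ$ be the locus of distinct points. Let $0<\mu<1/k$ and set $p=1-k\mu$. For $s\in(0,\infty)^k$ write $S=\sum s_i$ and $m(v)=S^{-1}\sum s_iv_i$. The formula
\[
Q_s(v,w)=\sum_i s_i\bigl(v_i-m(v)\bigr)\ov{\bigl(w_i-m(w)\bigr)}=\frac1S\sum_{i<j}s_is_j\,v_{ij}\ov{w_{ij}}
\]
defines a positive definite Hermitian form on $V$. Set $Q_s(v)=Q_s(v,v)$. Let $\E$ denote expectation on the simplex $S=1$ for the probability density proportional to $\prod s_i^{\mu-1}$, and define
\[
N(z)=N_\mu(z)=\E\bigl[Q_s(z)^p\bigr].
\]
For $z\in V^\circ$ and $v\in V$, put
\[
Q=Q_s(z),\qquad \lambda=\frac{Q_s(v,z)}{Q_s(z)},\qquad \theta=\frac{Q_s(v-\lambda z)}{Q_s(z)}.
\]
Comparing term by term gives $Q_s(v)\leq CQ_s(z)$ with $C$ independent of $s$. Hence $\lambda$ and $\theta$ are bounded in $s$, the function $N$ is smooth in $(\mu,z)$, and we may differentiate under $\E$. We obtain
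\begin{equation}\label{hess}
g_\mu(v):=\partial\bar\partial N(v,\bar v)=\E\bigl[Q^p(p\theta+p^2|\lambda|^2)\bigr],\qquad
\partial^2N(v,v)=-p(1-p)\,\E\bigl[Q^p\lambda^2\bigr].
\end{equation}
Thus $g=g_\mu$ is an $\s_k$-invariant K\"ahler metric on $V^\circ$. Define $\Omega(v,w)_i=\sum_{j\neq i}v_{ij}w_{ij}/z_{ij}$.

\begin{proposition}\label{flat}
We have
\begin{equation}\label{epd}
\partial^2N(v,w)+\mu\,\partial N\bigl(\Omega(v,w)\bigr)=0 .
\end{equation}
The metric $g_\mu$ is flat, with Levi-Civita connection $\nabla_vw=\partial_vw-\mu\Omega(v,w)$. It is a cone metric with radius $\sqrt N$.
\end{proposition}
\begin{proof}
Integration along rays shows that $N$ is a constant multiple of
\[
\int_{(0,\infty)^k}\bigl(1-e^{-Q_s(z)}\bigr)\,S^{-1}\prod s_l^{\mu-1}\,ds .
\]
Put $y_i=z_i-m(z)$ and $\rho=e^{-Q}S^{-1}\prod s_l^{\mu-1}$. We have $\partial Q/\partial z_i=s_i\bar y_i$, $\partial Q/\partial s_j=|y_j|^2$ and $\partial y_i/\partial s_j=-y_j/S$. For $i\ne j$, the operator $z_{ij}\partial_i\partial_j-\mu(\partial_i-\partial_j)$ therefore sends the integrand to the negative of
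\[
\bigl(z_{ij}s_is_j\bar y_i\bar y_j+\mu(s_i\bar y_i-s_j\bar y_j)\bigr)\rho
=\frac{\partial}{\partial s_j}\bigl(s_is_j\bar y_i\rho\bigr)-\frac{\partial}{\partial s_i}\bigl(s_is_j\bar y_j\rho\bigr).
\]
All terms are $O((Q+Q^2)\rho)$, hence integrable, and the boundary terms vanish because $0<\mu<1$. So $z_{ij}\partial_i\partial_jN=\mu(\partial_i-\partial_j)N$. Together with translation invariance, this is \eqref{epd}.

Equation \eqref{epd} says that the $(2,0)$-part of $\nabla dN$ vanishes. Applying $\bar\partial$ gives $\nabla g=0$. As $\nabla$ is torsion free, it is the Levi-Civita connection. Its curvature has type $(1,1)$ because $g$ is K\"ahler, and type $(2,0)$ because $\nabla$ is holomorphic, so it is zero. Finally, let $e$ be the real Euler field of $V$. Homogeneity gives $\grad N=2e/p$ and $|\grad N|^2=4N$, and we have just seen that $\nabla dN=2g$. These identities say that $g$ is a cone metric with radius $\sqrt N$.
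\end{proof}

\subsection{Collisions}
Equation \eqref{epd} is the Lauricella system. The affine functions of $\nabla$ are thus the constants and the linear combinations of the periods of
\[
\omega=\prod_i(x-z_i)^{-\mu}\,dx
\]
along arcs joining the $z_i$ \cite[\S1]{Loo}. We also need two further weights, for which we refer to \cite{DM,Loo,Th}.
\begin{itemize}
\item For $\mu=1/k$, the periods satisfy one affine relation. They give affine coordinates on the projectivization $\P V^\circ$, and their monodromy preserves a flat K\"ahler metric.
\item For $\mu=2/k$ with $k\geq4$, the periods give projective coordinates on the moduli space of $k$ distinct points of $\P^1$. Their monodromy preserves a Hermitian form of signature $(k-3,1)$, which is negative on the period vector. This gives a complex hyperbolic metric. Its completion consists of the configurations in which every point has multiplicity less than $k/2$.
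\end{itemize}

Suppose that $Z$ is the completion of a flat cone with linear charts in $\C^n$ and unitary transition maps. The complex hyperbolic metric of the unit ball in $\C^n$ then induces a metric on the open unit ball of $Z$. We call the resulting complete length space $H(Z)$.

The next lemma is the standard description of a collision; compare \cite[\S3]{Th} and \cite{CHL}. We recall why it holds. By convention $V_1$ is a point.

\begin{lemma}\label{product}
Let $z^0$ be a configuration of $r\geq2$ distinct points with multiplicities $k_1,\dots,k_r$, where $k_\alpha\mu<1$ for all $\alpha$. In the three cases $\mu<1/k$, $\mu=1/k$ and $\mu=2/k$, a neighborhood of $z^0$ is identified with a neighborhood of the origin in
\[
\C^{r-1}\times\prod V_{k_\alpha},\qquad \C^{r-2}\times\prod V_{k_\alpha},\qquad H\Bigl(\C^{r-3}\times\prod V_{k_\alpha}\Bigr),
\]
respectively. Here each $V_{k_\alpha}$ has the metric $g_\mu$. The identification is biholomorphic, is equivariant for $\prod\s_{k_\alpha}$, preserves the diagonals, and is an isometry away from them.
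\end{lemma}
\begin{proof}
By the versality theorem of Kostov and Lando \cite{KL}, near the $\alpha$th cluster there is a coordinate $\zeta$, depending holomorphically on $z$, in which $\omega=\prod(\zeta-\zeta_i)^{-\mu}d\zeta$. Here $i$ runs over the cluster and $\sum\zeta_i=0$. There is no resonance, since $k_\alpha\mu<1$. The periods inside the cluster are then the periods of the configuration $\zeta^\alpha=(\zeta_i)\in V_{k_\alpha}$.

On an annulus around the cluster, $\omega$ has a unique primitive that is $\zeta^{1-k_\alpha\mu}$ times a Laurent series. The differences of these primitives, along fixed paths between the annuli, are linear combinations of periods. Call them $u$. They are holomorphic at $z^0$. On the stratum of $z^0$ they are the periods of the collapsed configuration with weights $k_\alpha\mu$, so they give linear, affine or projective coordinates on that stratum, according to the case. The $\zeta^\alpha$ vanish on the stratum and have invertible derivative in the normal directions. Hence $u$ and the $\zeta^\alpha$ give coordinates in which the period map is a product.

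The full twist of the $\alpha$th cluster multiplies its inner periods by $e^{2\pi i(1-k_\alpha\mu)}\neq1$ and fixes the other coordinates. So the factors are orthogonal for the invariant Hermitian form. In the third case the period vector of $z^0$ is negative and lies in the $u$-factor, so the other factors are positive definite. The monodromy on the $\alpha$th factor is a reduced Burau representation, which is irreducible since $0<k_\alpha\mu<1$. Thus the form on this factor is a positive multiple of $g_\mu$. A dilation of $\zeta^\alpha$ absorbs the multiple.
\end{proof}

By induction on $k$, the completion of $(V^\circ,g_\mu)$ is $V$. Denote its distance function by $d_\mu$.

\begin{lemma}\label{distance}
\begin{enumerate}
\item A shortest path in $(V,d_\mu)$ with endpoints in $V^\circ$ lies in $V^\circ$.
\item The function $d_\mu(z,z')$ is continuous on $(0,1/k)\times V^\circ\times V^\circ$.
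\end{enumerate}
\end{lemma}
\begin{proof}
(1) Each $V_k$ has non-negative curvature in the sense of Alexandrov. For $k=2$ it is a cone of angle $2\pi p$. For $k\geq3$, Lemma~\ref{product} and induction show that its link has curvature at least $1$ locally, and hence globally \cite[Ch.~10]{BBI}. Moreover $V_k$ contains no line. Otherwise the splitting theorem would give a nonzero parallel vector field on $V_k^\circ$, whereas the full twist has holonomy $e^{\pm2\pi ip}\neq1$. So the vertex of $V_k$ is not an interior point of any shortest path.

Now take the first point at which a shortest path meets a diagonal. It is not the vertex. Projecting to a factor $V_{k_\alpha}$ with $k_\alpha\geq2$ in Lemma~\ref{product}, we get a non-constant shortest path through the vertex of that factor. This is a contradiction.

(2) Upper semicontinuity is clear. Let $\mu_n\to\mu$, and let $\gamma_n$ be paths in $V^\circ$ whose endpoints tend to $z,z'$ and whose $g_{\mu_n}$-lengths tend to $\ell<\infty$. We must show that $d_\mu(z,z')\leq\ell$.

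The integrand defining $g_\mu$ in \eqref{hess} makes sense at every $x\in V\setminus0$. It lies between $p^2$ and $p$ times $Q_s(x)^{p-1}Q_s(v)$. We use it to extend $g_\mu$ to $V\setminus0$, allowing the value $\infty$. On bounded sets the $g_{\mu_n}$ dominate a fixed Euclidean metric, and the $\gamma_n$ stay bounded because $\sqrt N$ is $1$-Lipschitz. A subsequence therefore converges uniformly to a Lipschitz path $\gamma$ in $V$. If we restrict $\E$ to a compact subset of the open simplex, we get continuous metrics on $V\setminus0$ that converge locally uniformly as $n\to\infty$. Lower semicontinuity of length, followed by monotone convergence, gives
\[
\int g_\mu(\gamma')^{1/2}\leq\ell .
\]
The set where $\gamma=0$ can be ignored, as $\gamma'=0$ almost everywhere on it.

For almost every $w\in V$, the translate $\gamma+w$ lies in $V^\circ$. The average of $Q_s(x+w)^{p-1}$ over $|w|<\epsilon$ is at most $CQ_s(x)^{p-1}$, with $C$ independent of $s$, $x$ and $\epsilon$. This is obvious if $Q_s(x)\geq4\epsilon^2\|Q_s\|$. Otherwise, bound $Q_s$ below by $\|Q_s\|\,|\xi|^2$, where $\xi$ is the coordinate along a top eigenvector, and use the local integrability of $|\xi|^{2p-2}$ on $\C$. By dominated convergence, the average length of $\gamma+w$ has upper limit at most $\ell$ as $\epsilon\to0$.
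\end{proof}

\section{Increasing the weight}\label{flow}

The metrics $g_\mu$ blow up at different rates along the diagonals, so the identity map is not bi-Lipschitz between them. We compare them by a flow.

\begin{theorem}\label{monotone}
Let $0<\mu_0<1/k$. There is an isotopy $\Phi_\mu$ of $V^\circ$, for $\mu_0\leq\mu<1/k$, by $\s_k$-equivariant diffeomorphisms, with $\Phi_{\mu_0}$ the identity and $N_\mu\circ\Phi_\mu=N_{\mu_0}$. The metrics $h_\mu=\Phi_\mu^*g_\mu$ have the following properties.
\begin{enumerate}
\item $-(2k/p)\,h_\mu\leq\partial_\mu h_\mu\leq0$.
\item On the hypersurface $N_{\mu_0}=1$ we have $h_\mu\leq\epsilon(\mu)h_{\mu_0}$, where $\epsilon(\mu)\to0$ as $\mu\to1/k$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $\dot N=\partial_\mu N$, and consider the time-dependent vector field
\[
X=-\frac14\grad_{g_\mu}\Bigl(\dot N+\frac kpN\Bigr).
\]
It is smooth on $V^\circ$ and $\s_k$-invariant. We show that its flow has the required properties.

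\smallskip\noindent\textbf{The flow preserves $N$.}
Differentiating $eN=2pN$ in $\mu$ gives $e\dot N=2p\dot N-2kN$. Since $\grad N=2e/p$,
\[
XN=-\frac1{2p}\,e\Bigl(\dot N+\frac kpN\Bigr)=-\dot N .
\]

\smallskip\noindent\textbf{The flow decreases lengths.}
Differentiating \eqref{epd} in $\mu$ shows that the $(2,0)$-part of $\nabla d\dot N$ is $-\partial N\circ\Omega=\mu^{-1}\partial^2N$. Its $(1,1)$-part is given by $\partial\bar\partial\dot N=\partial_\mu g$. Hence
\[
\nabla d\dot N(v,v)=2\partial_\mu g(v)+2\mu^{-1}\Re\partial^2N(v,v).
\]
Now use $L_{\grad f}\,g=2\nabla df$, the formulas \eqref{hess}, and $1-p=k\mu$. The result is
\begin{equation}\label{rate}
D(v):=-(\partial_\mu+L_X)g(v)=\frac1\mu\Re\partial^2N(v,v)+\frac kp\,g(v)
=k\,\E\bigl[Q^p\bigl(\theta+2p(\Im\lambda)^2\bigr)\bigr].
\end{equation}
So $0\leq D\leq(2k/p)g$. This proves (1) wherever the flow is defined.

\smallskip\noindent\textbf{The flow is complete.}
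Let $z(\mu)$ be a trajectory, with $\mu$ confined to a compact subinterval of $(0,1/k)$. For each transposition $\tau$, the curve $\tau z(\mu)$ is also a trajectory. By Lemma~\ref{distance}, the function
\[
f_\tau(\mu)=\log d_\mu\bigl(z(\mu),\tau z(\mu)\bigr)
\]
is continuous, and at each time the distance is realized by a compact path in $V^\circ$. We can flow this path for a short time in either direction. By \eqref{rate},
\[
\limsup_{t\to0}\frac{f_\tau(\mu+t)-f_\tau(\mu)}{|t|}\leq \frac kp .
\]
Therefore $f_\tau$ is Lipschitz, and in particular bounded below.

Let $z_i,z_j$ be a closest pair of the configuration $z$, at distance $2\delta$. All other points are at distance at least $\sqrt3\,\delta$ from their midpoint. Rotate the pair through the angle $\pi$ about the midpoint. Along this path the velocity $v$ satisfies $|v_{lm}|\leq C|z_{lm}|$ for all $l,m$. Hence
\[
g_\mu(v)\leq \E\bigl[Q_s(z)^{p-1}Q_s(v)\bigr]\leq C'\,\E\bigl[Q_s(v)^p\bigr]\leq C''\delta^{2p}.
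\]
The lower bound on $f_{(ij)}$ thus bounds $\delta$ below. Since $N$ is constant along the trajectory, the trajectory stays in a compact subset of $V^\circ$. So it extends in both directions, and the flow defines diffeomorphisms $\Phi_\mu$.

\smallskip\noindent\textbf{The link collapses.}
Fix $z\in V^\circ$, and write $\nu(f)=\E[Q^pf]/N$. We claim that for all small $p$, and all $z$ and $v$,
\begin{equation}\label{poincare}
\nu\bigl((\Re\lambda)^2\bigr)-\nu(\Re\lambda)^2\leq C_1\,\nu(\theta),
\end{equation}
with $C_1$ independent of $p$, $z$ and $v$.

For functions of $s$ that are homogeneous of degree zero, $\E$ can be computed by taking the $u_i=\log s_i$ to be independent, each with density $e^{\mu u-e^u}/\Gamma(\mu)$. This density is log-concave, and its variance is bounded for $\mu\geq\mu_0$. By \cite{Bob} and tensorization, the product measure satisfies a Poincar\'e inequality $\operatorname{Var}(f)\leq C_0\,\E|\nabla_uf|^2$ with $C_0$ independent of $\mu$.

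The measure $\nu$ has density proportional to $e^W$ with respect to this product measure, where $W=p\log(Q_s(z)/S)$. The ratio $Q_s(z)/S$ is a quotient of two quadratic forms in $s$ with non-negative coefficients, so $|\nabla_uW|\leq4p$. Let $f=\Re\lambda-c$, with the constant $c$ chosen so that $\E[fe^{W/2}]=0$. The Poincar\'e inequality for $fe^{W/2}$ gives
\[
\|f\|_{L^2(\nu)}\leq\sqrt{C_0}\,\bigl(\|\nabla_uf\|_{L^2(\nu)}+2p\|f\|_{L^2(\nu)}\bigr).
\]
With $w=v-\lambda z$ we have
\[
\frac{\partial\lambda}{\partial u_i}=\frac{s_i\,(w_i-m(w))\,\ov{(z_i-m(z))}}{Q_s(z)},
\]
and so $|\nabla_u\lambda|^2\leq\theta$. For $4p\sqrt{C_0}\leq1$ we obtain \eqref{poincare} with $C_1=4C_0$.

A vector $v$ is tangent to a level set of $N$ exactly when $\nu(\Re\lambda)=0$. For such $v$, and $p$ so small that also $C_1p\leq1$, formulas \eqref{hess}, \eqref{rate} and \eqref{poincare} give
\[
g(v)\leq N\bigl(2p\,\nu(\theta)+p^2\nu((\Im\lambda)^2)\bigr)\leq\frac{2p}kD(v).
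\]
Thus $\partial_\mu h_\mu\leq-(k/2p)h_\mu$ on the link. The integral of $k/2p$ diverges at $\mu=1/k$, which proves (2).
\end{proof}

\section{Short loops}\label{loops}

Let $L$ be a complete length space that is locally CAT(1). We use two results from \cite[Ch.~9]{AKP}. Neither requires local compactness.
\begin{itemize}
\item \emph{Lifting globalization theorem.} For each $x\in L$ there is a geodesic CAT(1) space $B$, a point $\hat x\in B$ and a locally distance preserving map $(B,\hat x)\to(L,x)$, such that every path from $x$ of length less than $\pi/2$ has a unique lift starting at $\hat x$.
\item \emph{Generalized Hadamard--Cartan theorem.} The space $L$ is CAT(1) if and only if every loop of length less than $2\pi$ is null-homotopic through loops of length less than $2\pi$.
\end{itemize}
Call a Lipschitz loop \emph{$\ell$-shrinkable} if a Lipschitz homotopy through loops of length at most $\ell$ joins it to a constant loop. For compact spaces, the following lemma is due to Bowditch \cite{Bow}.

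\begin{lemma}\label{bowditch}
If a loop of length $\ell_0$ in $L$ is $\ell$-shrinkable for some $\ell<2\pi$, then it is $\ell_0$-shrinkable.
\end{lemma}
\begin{proof}
Call a loop of length at most $\ell$ \emph{liftable} if it is the image of a closed loop in a geodesic CAT(1) space under a locally distance preserving map. The lift lies in a ball of radius $\ell/4<\pi/2$, centered at the midpoint of two points that bisect it. Geodesic contraction of this ball to its center does not increase lengths. So a liftable loop is shrinkable through loops no longer than itself.

The contraction also gives a continuous family of paths of length at most $\ell/4$ from one point $x\in L$ to the points of the loop. Suppose that a second loop of length at most $\ell$ is joined to the first by a homotopy whose tracks are shorter than $\pi/2-\ell/4$. Prolong the paths by these tracks, and lift them to the space $B$ attached to $x$. The lifts vary continuously, so the second loop is liftable. A Lipschitz homotopy starting from a constant loop consists of finitely many such steps.
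\end{proof}

\begin{proposition}\label{criterion}
Let $d_t$ be complete, locally CAT(1) length metrics on a set $L$, for $t$ in an interval with least element $t_0$. Suppose that there is a continuous function $c$ with
\[
d_{t'}\leq d_t\leq e^{c(t')-c(t)}d_{t'}\qquad\text{for } t\leq t'.
\]
Suppose also that one of the following holds:
\begin{enumerate}
\item some $(L,d_t)$ is CAT(1);
\item $L$ is simply connected, and for every $\epsilon>0$ there is a $t$ with $d_t\leq\epsilon\, d_{t_0}$.
\end{enumerate}
Then $(L,d_{t_0})$ is CAT(1).
\end{proposition}
\begin{proof}
Let $\gamma$ be a loop of $d_{t_0}$-length $\ell$, with $0<\ell<2\pi$, parametrized by arc length. Its length is at most $\ell$ for every $d_t$. It is $\ell$-shrinkable for some $d_{t_1}$. This is clear in case (1). In case (2), subdividing a null-homotopy and filling in the small pieces by geodesics gives a Lipschitz null-homotopy, and its loops are shorter than $\ell$ once $\epsilon$ is small.

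Divide $[t_0,t_1]$ into finitely many intervals $[t,t']$ with $e^{c(t')-c(t)}\ell<2\pi$. If $\gamma$ is $\ell$-shrinkable for $d_{t'}$, then it is $e^{c(t')-c(t)}\ell$-shrinkable for $d_t$. By Lemma~\ref{bowditch} it is $\ell$-shrinkable for $d_t$. Descending to $t_0$, we conclude by the generalized Hadamard--Cartan theorem.
\end{proof}

\section{The moduli of marked trigonal curves}\label{marked}

\subsection{Covers of the affine line}
Consider simply branched triple covers of $\C$, possibly disconnected, with $k$ branch points. We take them up to translation, and we label the sheets far out along the positive real axis. They form a covering space of $V_k^\circ/\s_k$. Its fiber is the set of \emph{colorings}, that is, $k$-tuples of transpositions in $\s_3$, with the Hurwitz action of the braid group. A half twist about two points fixes a coloring if the two colors are equal. Otherwise it moves the coloring in an orbit of length three.

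Let $Y^\circ$ be a component of this covering space, and let $\ov Y$ be the normalization of $V_k/\s_k$ in it. Let $Y\subset\ov Y$ be the open set where each cluster is either a single point or a pair of points with different colors. Such a pair is a point of triple ramification. Its deformations are $x=y^3+ay+t$, with discriminant a multiple of $a^3$; see \cite[\S7]{D}. Thus $Y$ is a manifold, and it is a component of the space of labeled covers with smooth source and branch divisor of degree $k$. We call $Y$ a \emph{component with $k$ points}. It is \emph{constant} if its colorings are constant, in which case $Y=V_k^\circ/\s_k$. Otherwise its covers are connected.

Give $Y^\circ$ the metric $g_\mu$, and let $R_\mu(Y)$ be the completion of the preimage of $Y^\circ$ in the universal cover $\tw Y$. It is a Euclidean cone containing $\tw Y$. The group $\pi_1(Y)$ acts cocompactly on its link $L_\mu(Y)$. Say that $\mu$ is \emph{allowed} for $Y$ if $0<\mu<1/k$ and, when $Y$ is not constant, $\mu\leq1/6$.

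A point $y\in\ov Y$ other than the vertex consists of a configuration with multiplicities $k_1,\dots,k_r<k$, together with an orbit of colorings under the product of the braid groups of the clusters. By Lemma~\ref{product}, near $y$ the pair $(\ov Y,Y)$ is isometric to
\begin{equation}\label{local}
\Bigl(\C^{r-1}\times\prod\ov Y_\alpha,\ \ \C^{r-1}\times\prod Y_\alpha\Bigr)
\end{equation}
near the origin, where $Y_\alpha$ is a component with $k_\alpha$ points. We call the $Y_\alpha$ the \emph{local factors}. A weight allowed for $Y$ is allowed for all of them. We say that $Y$ has \emph{injective local groups} if $\prod\pi_1(Y_\alpha)\to\pi_1(Y)$ is injective for every such $y$.

\begin{lemma}\label{step}
Let $Y$ have $k\geq3$ points and injective local groups. Suppose that $R_\mu(Y_\alpha)$ is CAT(0) for every local factor $Y_\alpha$ and every $\mu$ allowed for $Y$. Suppose also that $Y$ is constant, or that $k\geq6$, or that $k\le 5$ and $R_{1/6}(Y)$ is CAT(0). Then $R_\mu(Y)$ is CAT(0) for every allowed $\mu$.
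\end{lemma}
\begin{proof}
By injectivity, the preimage in $\tw Y$ of a neighborhood \eqref{local} is a disjoint union of universal covers. So away from its vertex $R_\mu(Y)$ is locally isometric to spaces $\C^{r-1}\times\prod R_\mu(Y_\alpha)$. Hence $L_\mu(Y)$ is complete and locally CAT(1). Small balls in $L_\mu(Y)$ meet $\tw Y$ in dense connected sets, so every loop can be pushed into $L_\mu(Y)\cap\tw Y$. This set is a deformation retract of $\tw Y$. Therefore $L_\mu(Y)$ is simply connected.

Fix an allowed weight $\mu_0$. The isotopy of Theorem~\ref{monotone} lifts to every covering space of $V^\circ/\s_k$. It is bi-Lipschitz, so it extends to the completions. It identifies the links $L_\mu(Y)$, for allowed $\mu\geq\mu_0$, with a single set carrying metrics as in Proposition~\ref{criterion}. If $Y$ is constant or $k\geq6$, then every $\mu<1/k$ is allowed, and case (2) of that proposition applies. In the remaining situation, case (1) applies at $\mu=1/6$.
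\end{proof}

\subsection{Constant components and components with few points}

\begin{lemma}\label{base}
If $Y$ is constant or has at most five points, then $Y$ is aspherical, $Y$ has injective local groups, and $R_\mu(Y)$ is CAT(0) for every allowed $\mu$.
\end{lemma}
\begin{proof}
We first note a fact about the complement of a finite hyperplane arrangement. The fundamental group of its intersection with a small ball about a point $x$ injects into the global fundamental group. Indeed, it maps isomorphically to the fundamental group of the complement of the hyperplanes through $x$. This injectivity persists for the quotient by a finite linear group acting freely on the complement.

A constant component is a configuration space. So it is aspherical and has injective local groups. For $k=1$ it is a point, and for $k=2$ the space $R_\mu(Y)$ is the cone over a line. Lemma~\ref{step} and induction settle all $k$.

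Now let $Y$ be non-constant. If $k=2$, then $Y\cong\C$ is a cone of angle $3\pi(1-2\mu)\geq2\pi$, and we are done. Let $3\leq k\leq5$. For $\mu=1/6$, the cone angle of $V_k/\s_k$ along the discriminant is $2\pi/3$. In this case the period map identifies $V_k/\s_k$ isometrically with $\C^{k-1}/W_k$, where $W_k$ is the quotient of the braid group by the cubes of the half twists \cite[\S5]{CHL}. The groups $W_2,W_3,W_4,W_5$ are the complex reflection groups $\Z/3$, $G_4$, $G_{25}$, $G_{32}$. All their reflections have order three, and two reflections with the same determinant either commute or satisfy the braid relation \cite{LT}.

The cube of a half twist fixes every coloring. Hence $\ov Y=\C^{k-1}/G$, where $G\subset W_k$ is the stabilizer of a coloring. Let $\mathcal A$ be the union of the mirrors of the reflections in $G$. These are the mirrors along which two points of equal color collide. Among any three colored points, a Hurwitz move produces an adjacent pair of equal color. It follows that
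\[
Y=(\C^{k-1}\setminus\mathcal A)/G .
\]
The action is free. Indeed, the stabilizer in $W_k$ of a point outside $\mathcal A$ is a product of copies of $\Z/3$, one for each colliding pair, and it acts freely on the orbit of the coloring.

Consider the group generated by the reflections in $G$. By the Shephard--Todd classification, an irreducible reflection group whose reflections all have order three is one of $\Z/3$, $G_4$, $G_5$, $G_{20}$, $G_{25}$, $G_{32}$. The standard generators of $G_5$ and $G_{20}$ neither commute nor satisfy the braid relation, so these two do not occur. Therefore $\C^{k-1}\setminus\mathcal A$ is an orthogonal product of a vector space and mirror complements of groups $W_j$. Each of the latter covers a constant component with weight $1/6$. So $Y$ is aspherical and has injective local groups, and $R_{1/6}(Y)$ is a product of CAT(0) spaces. Lemma~\ref{step} and induction on $k$ give the smaller weights.
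\end{proof}

\subsection{From the local models to the moduli space}
Let $\cP$ be a connected component of one of the following effective orbifolds.
\begin{itemize}
\item \emph{The marked case:} $\T_{g;1/r}$ with $k=2g+5-r\geq6$ and $\mu=1/k$. Placing the marked point at infinity leaves a branch divisor of degree $k$ in $\C$. We pull back the flat metric of $\P V_k^\circ/\s_k$.
\item \emph{The unmarked case:} $\T_g$ with $k=2g+4\geq12$ and $\mu=2/k$. We pull back the complex hyperbolic metric.
\end{itemize}
The metric completion $\ov\cP$ is a finite branched cover of the completed space of configurations. By Lemma~\ref{product}, each point of $\ov\cP$ has a neighborhood $U$ such that $U\cap\cP$ is finitely covered by the part of $\C^n\times\prod Y_\alpha$ lying in a small ball about the origin. Here the $Y_\alpha$ are components with fewer than $1/\mu$ points. Put $Z=\C^n\times\prod R_\mu(Y_\alpha)$. The \emph{model} at this point is $Z$ in the marked case and $H(Z)$ in the unmarked case.

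\begin{proposition}\label{global}
Suppose that all these $Y_\alpha$ are aspherical and have injective local groups, and that all the models are CAT(0). Then the universal cover of $\cP$ is a contractible manifold, its completion is CAT(0), and all the maps $\prod\pi_1(Y_\alpha)\to\pi_1(\cP)$ are injective.
\end{proposition}
\begin{proof}
Let $\hat U$ be the ball about the origin in the model that corresponds to $U$. Its part over $\cP$ is the universal cover of $U\cap\cP$. The group $\Gamma_U=\pi_1(U\cap\cP)$ acts effectively on $\hat U$ by isometries, with quotient $U$. It contains $\prod\pi_1(Y_\alpha)$.

Because the $Y_\alpha$ have injective local groups, a small ball about any point of $\hat U$ is a chart of the same kind, attached to the image of that point in $\ov\cP$. So the charts are compatible. The germs of isometries between them that lie over the identity of $\ov\cP$ form a groupoid of local isometries, with complete orbit space $\ov\cP$. This groupoid is Hausdorff, since such a germ extends uniquely over small balls and is determined by its restriction to any open subset. The charts have curvature at most zero.

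We apply the developability theorem of Gromov and Haefliger \cite[III.$\mathcal G$.2.15]{BH}: a connected, complete, Hausdorff groupoid of local isometries of non-positive curvature is equivalent to the action of a group $\Gamma$ on a CAT(0) space $\hat X$. In particular each $\Gamma_U$ injects into $\Gamma$. The preimage $X\subset\hat X$ of $\cP$ is a manifold, and $\cP=[X/\Gamma]$.

The small balls $\hat U$ form a basis for the topology of $\hat X$, and they are contractible. A radial homeomorphism identifies $\hat U\cap X$ with $\C^n\times\prod\tw Y_\alpha$, which is also contractible. A map that is a weak homotopy equivalence over each member of a basis is a weak homotopy equivalence \cite[Theorem~6]{McC}. So $X\to\hat X$ is one, and $X$ is contractible. Thus $X$ is the universal cover of $\cP$, its completion is $\hat X$, and $\Gamma=\pi_1(\cP)$.
\end{proof}

\begin{theorem}\label{induction}
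\begin{enumerate}
\item Every component $Y$ is aspherical and has injective local groups, and $R_\mu(Y)$ is CAT(0) for every allowed $\mu$.
\item If $2g+5-r\geq6$, then the universal cover of $\T_{g;1/r}$ is a contractible manifold with CAT(0) completion.
\end{enumerate}
\end{theorem}
\begin{proof}
We prove both statements by induction on the number $k$ of points. By Lemma~\ref{base}, we may assume that $k\geq6$, that $Y$ is non-constant, and that (1) holds for fewer than $k$ points.

The weight $1/k$ is at most $1/6$, so it is allowed for every component with fewer than $k$ points. Hence Proposition~\ref{global} applies in the marked case. This proves (2) for $2g+5-r=k$.

The covers parametrized by $Y$ are connected. Forgetting the labels and dividing by scalings maps $Y$ onto a component $\cP$ of some $\T_{g;1/r}$ with $2g+5-r=k$. This map is a finite covering followed by a $\C^*$-bundle, so $Y$ is aspherical. The local factors of $Y$ are those of $\cP$. Their groups inject into $\pi_1(\cP)$, and hence into $\pi_1(Y)$. Lemma~\ref{step} now gives the rest of (1).
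\end{proof}

\section{The case of unmarked curves}\label{sec:unmarked}

To apply Proposition~\ref{global} to $\T_g$, we must pass from $Z$ to $H(Z)$. We use Allcock's extension theorem.

\begin{theorem}[{\cite[Theorem~3.1]{Al13}}]\label{allcock}
Let $X$ be a complete geodesic space and $\Delta$ a nonempty closed convex subset. Then $X$ is CAT(0) provided that:
\begin{enumerate}
\item[(A)] every geodesic triangle with a vertex in $\Delta$ satisfies the CAT(0) inequality;
\item[(B)] for $c\in\Delta$, local geodesics in the completed tangent space at $c$ are determined by their endpoints;
\item[(C)] for some $\eta>0$ and all $x\notin\Delta$, the closed ball of radius $\eta\,d(x,\Delta)$ about $x$ is complete and CAT(0).
\end{enumerate}
\end{theorem}

\begin{proposition}\label{hyperbolic}
Let $R=\prod R_\mu(Y_\alpha)$, where $\mu$ is allowed for every $Y_\alpha$, and let $Z=\C^n\times R$. Then $H(Z)$ is CAT(0).
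\end{proposition}
\begin{proof}
We use induction on $\dim R$. If $R$ is a point, then $H(Z)$ is complex hyperbolic space. In general $Z$ is CAT(0) by Theorem~\ref{induction}.

Let $\Delta\subset H(Z)$ be the unit ball of $\C^n$. An automorphism of this ball extends to an isometry of $H(Z)$ by the usual formula. That formula multiplies the $R$-coordinate by a nowhere vanishing function on $\Delta$, which makes sense after a choice of logarithm. So we can move any $c\in\Delta$ to the origin. We record two properties of $H(Z)$.

\smallskip\noindent\emph{The exponential map.}
At $c=0$, radial geodesics define a homeomorphism $\exp_c\colon Z\to H(Z)$ that preserves distance from the origin. Its inverse is $1$-Lipschitz. It is Lipschitz on bounded sets, with constant $1+O(t^2)$ on the ball of radius $t$ as $t\to0$. These statements hold in each linear chart, and hence for the length metrics.

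\smallskip\noindent\emph{Conical charts.}
Near a nonzero point, $R$ is isometric to a product $\C^l\times R'$, where $R'$ is of the same kind as $R$ and has smaller dimension. The radial vector field of $R$ is tangent to the stratum $\C^l$ and has covariant derivative the identity. So we can choose the origin of $\C^l$ in such a way that the isometry commutes with dilations. By cocompactness there is an $\eta_0>0$ such that the cone over every ball of radius $\eta_0$ in the link of $R$ lies in one such chart. Taking the product with $\C^n$ identifies a conical open subset of $H(Z)$, locally isometrically, with a conical open subset of
\[
H'=H(\C^{n+l}\times R').
\]
The space $H'$ is CAT(0) by induction. It contains $\Delta$ as a convex subset, and the identification preserves the distance to $\Delta$.

\smallskip
Let $X\subset H(Z)$ be the closed $1$-neighborhood of $\Delta$. Retraction along the geodesics normal to $\Delta$ is $1$-Lipschitz, so $X$ is a complete length space.

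Let $x\in X\setminus\Delta$, and move the nearest point of $\Delta$ to the origin. For a uniform $\eta>0$, the ball of radius $3\eta\,d(x,\Delta)$ about $x$ lies in a conical chart. So the closed ball in $X$ of radius $\eta\,d(x,\Delta)$ is isometric to the intersection of two closed convex subsets of $H'$. Thus $X$ satisfies (C).

Next let $c\in\Delta$, and move $c$ to the origin. Consider a triangle with vertex $c$, two radial sides, and a geodesic third side within distance $\epsilon$ of a point $x\notin\Delta$. Suppose that $\epsilon$ is small in terms of an upper bound for $d(c,x)$ and a lower bound for $d(x,\Delta)$. Then a conical chart carries the triangle to a geodesic triangle in $H'$, whose comparison angle at $c$ is $O(\epsilon/d(c,x))$. By comparison in $H'$, a geodesic joining two points of this triangle is seen from $c$ within an angle $O(\epsilon/d(c,x))$ of the direction of $x$. It therefore stays in the chart, and gives a path of the same length in $H(Z)$. Hence the original triangle satisfies the CAT(0) inequality. We call such triangles \emph{narrow}.

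We do not yet know that $X$ is geodesic, so we apply Theorem~\ref{allcock} to its ultrapower $X^\omega$, which is complete and geodesic. As $\Delta$ is proper, it equals its own ultrapower. The properties of $\exp_c$ pass to $X^\omega$. They show that the geodesics starting at $c\in\Delta$ are the radial ones, so that $\Delta$ is convex. They also show that the tangent space at $c$ is the CAT(0) space $Z^\omega$, which gives (B). Condition (C) passes to ultrapowers.

For (A), take a geodesic triangle with vertex $c\in\Delta$ and opposite side $\gamma$. Suppose first that $\gamma$ misses $\Delta$. By (C), short pieces of $\gamma$ are limits of geodesics of $X$. Joining these pieces to $c$ divides the triangle into finitely many limits of narrow triangles, and Alexandrov's lemma \cite[I.2.16]{BH} gives the CAT(0) inequality. If $\gamma$ meets $\Delta$ only at an endpoint, the inequality follows by continuity. If $\gamma\subset\Delta$, it holds because $\Delta$ is a complex hyperbolic space. In general $\gamma\cap\Delta$ is a segment, and one more subdivision reduces us to these cases.

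So $X^\omega$ is CAT(0). Its subspace $X$ is a complete length space satisfying the CAT(0) four-point condition, so $X$ is CAT(0) as well. Together with the conical charts, this shows that $H(Z)$ is locally CAT(0). It is complete and contractible, and the Cartan--Hadamard theorem finishes the proof.
\end{proof}

\begin{theorem}\label{unmarked}
For $g\geq4$, the universal cover of $\T_g$ is a contractible manifold, and its completion in the complex hyperbolic metric is CAT(0).
\end{theorem}
\begin{proof}
Here $\mu=2/(2g+4)\leq1/6$. Each cluster in the completed configuration space has fewer than $g+2=1/\mu$ points. So $\mu$ is allowed for every component $Y_\alpha$ that occurs. Theorem~\ref{induction} and Proposition~\ref{hyperbolic} verify the hypotheses of Proposition~\ref{global}.
\end{proof}

\begin{remark}
The argument is special to degree three. In degree $d\geq4$, two branch points with disjoint transpositions can collide without making the curve singular. The cone angle along this divisor is $2\pi(1-2\mu)<2\pi$.

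Asphericity itself can also fail. Consider degree $d$ covers of genus one with a marked unramified fiber, and order the points of that fiber. Such a cover is determined by a point of $\M_{1,d}$ together with the residues at the $d$ poles. The residues are nonzero, have sum zero, and matter only up to scale. The moduli space is therefore a bundle over the aspherical orbifold $\M_{1,d}$, whose fiber is the complement of $d$ general hyperplanes in $\P^{d-2}$. For $d\geq4$ this fiber has $\pi_{d-2}\neq0$ \cite{Hat}, so the moduli space is not aspherical. For $d=3$ it is the case $k=6$, $r=1$ of Theorem~\ref{induction}. We do not know what happens for a fixed degree $d\geq4$ and large genus.
\end{remark}

\end{document}
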